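# Universal dynamics in every dimension: unipotent periodic points and heteroclinic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffeomorphism of an $n$-manifold is *universal* if its rescaled return maps approximate every orientation-preserving embedding of the $n$-ball in $\mathbb R^n$. Universal diffeomorphisms were known to be locally generic in the $C^1$ topology and on surfaces. We prove that they are locally $C^r$-generic for all $n\ge3$ and $2\le r\le\infty$. The region where they are generic has the same closure as the set of diffeomorphisms with a periodic point whose multipliers all equal $1$. For orientation-preserving maps, we also show that a homoclinic or heteroclinic cycle of generic saddles generates universal dynamics if and only if it has no dominated splitting and neither contracts nor expands volume.

## 1. Introduction

Ovsyannikov [Ov] showed that discrete Lorenz attractors are born from certain three-dimensional heteroclinic cycles, extending earlier work on cycles with saddle-foci [GST]. The hypotheses in these papers are designed to remove the obstructions to fully three-dimensional dynamics. Behind them lies a general expectation, stated by Turaev as a guiding principle [Tu, §1]: when such obstructions are absent, bifurcations should produce *every* dynamics of the full dimension. We prove this for cycles of generic saddles in every dimension $n\ge3$.

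### Definitions

Let $M$ be a closed manifold of dimension $n\ge3$, let $r\in\{2,3,\dots,\infty\}$, and let $\Omega\subset M$ be open and nonempty. Let $\mathbb B\subset\mathbb R^n$ be the closed unit ball and $\mathcal E^r$ the space of orientation-preserving $C^r$ embeddings $\mathbb B\to\mathbb R^n$.

A *renormalization* of $f\in\mathrm{Diff}^r(M)$ in $\Omega$ is a map $\psi^{-1}\circ f^N\circ\psi|_{\mathbb B}$ with $N\geq 1$. Here $\psi:\mathbb R^n\to M$ is a smooth embedding, $f^N\psi(\mathbb B)\subset\psi(\mathbb R^n)$, and the sets $f^i\psi(\mathbb B)$, $0\le i<N$, are pairwise disjoint and lie in $\Omega$. We call $f$ *universal in $\Omega$* if every element of $\mathcal E^r$ is a $C^r$ limit of such renormalizations. When $\Omega=M$ we just say *universal*.

A *spot* in $\Omega$ is an open ball $D$ such that $f^N|_D=\mathrm{id}$ and the sets $f^i(D)$, $0\le i<N$, are pairwise disjoint and lie in $\Omega$. A periodic orbit is *unipotent* if all its multipliers equal $1$.

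### Previous results

- Bonatti and Díaz [BD] proved that universal maps are locally generic in the $C^1$ topology; see also [BB]. Their perturbations are not $C^2$-small.
- Turaev [Tu] proved local $C^r$-genericity on surfaces. He also showed that, in every dimension at least two, a map with a spot can be approximated by universal maps. Berger, Gourmelon and Helfter [BGH] strengthened the underlying theorem on maps close to the identity.
- Higher-dimensional analogues are known within the reversible and symplectic classes, near elliptic orbits; see [GT] and the account in [MT, §1.3].
- For general diffeomorphisms in higher dimension, Mints and Turaev [MT] proved that *one- or two-dimensional* universal dynamics is generic in Newhouse domains, including in the analytic category.
- Gourmelon [Go] announced results on the birth of sinks and sources, and on the approximate Lyapunov spectra of periodic orbits, near cycles without domination.

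To our knowledge, no open subset of $\mathrm{Diff}^r(M)$ with generic universality of full dimension was known for any $n\ge3$ and $r\ge2$.

### New results

**Theorem A.** *There is a nonempty open set $\mathcal U(\Omega)\subset\mathrm{Diff}^r(M)$ such that the diffeomorphisms universal in $\Omega$ form a residual subset of $\mathcal U(\Omega)$. The following three sets have the same $C^r$ closure:*

1. *the set $\mathcal U(\Omega)$;*
2. *the diffeomorphisms with a spot in $\Omega$;*
3. *the diffeomorphisms with a unipotent periodic orbit in $\Omega$.*

Thus $n$ conditions on the first derivative at one periodic orbit give access to all $n$-dimensional dynamics, even in the $C^\infty$ topology. Nothing is assumed about the nonlinear terms.

Order the multipliers of a saddle so that $|\lambda_1|\ge\dots\ge|\lambda_n|$. Its *Jacobian* is $|\lambda_1\cdots\lambda_n|$. It has a *pair at $j$* if $\lambda_{j+1}=\bar\lambda_j\notin\mathbb R$ and no other multiplier has this modulus. It is *generic* if equal moduli occur only in such pairs.

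A *cycle* $\Gamma$ is the union of saddle periodic orbits $O_i$, $i\in\mathbb Z/\ell\mathbb Z$, $\ell\ge1$, and of pairwise distinct nonperiodic orbits of points $z_i\in W^u(O_i)\cap W^s(O_{i+1})$. The saddles may repeat and may have different indices. No nondegeneracy is required of the intersections.

A *dominated splitting* is a continuous invariant splitting $T_\Gamma M=E\oplus F$ into nonzero bundles of constant dimension such that $\|Df^N|_E\|\,\|(Df^N|_F)^{-1}\|<1$ at every point, for some $N$.

**Theorem B.** *Let $f\in\mathrm{Diff}^r(M)$ preserve an orientation of $M$. Let $\Gamma$ be a cycle of generic saddles with Jacobians $J_i$. The following are equivalent:*

*(a) $\Gamma$ has no dominated splitting, and $\min J_i\le1\le\max J_i$;*

*(b) $f\in\overline{\mathcal U(\Omega)}$ for every open neighbourhood $\Omega$ of $\Gamma$.*

The first corollary extends Turaev's theorem on the absolute Newhouse domain to higher dimensions.

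**Corollary C.** *Let $\mathcal N$ be an open set of orientation-preserving $C^r$ diffeomorphisms with a continuously varying saddle $P$, and put $u=\dim W^u(P)$. Suppose that maps with a homoclinic tangency of $P$ are dense in $\mathcal N$. Suppose also that, throughout $\mathcal N$, the saddles homoclinically related to $P$ include*

- *one with Jacobian less than $1$ and one with Jacobian greater than $1$;*
- *one with a pair at $j$, for each $j\in\{1,\dots,n-1\}\setminus\{u\}$.*

*Then a generic element of $\mathcal N$ is universal.*

**Corollary D.** *Every orientation-preserving diffeomorphism with one of the cycles of [Ov] (Cases I–III) lies in the closure of an open set in which generic maps are universal.*

A single element of $\mathcal E^r$ can contain any finite number of disjoint rescaled copies of a given one. So a universal map has infinitely many attractors of every kind that occurs robustly in a ball, and likewise for repellers. For $n=3$ this includes discrete Lorenz attractors [GOST, CTZ]. Unlike [Ov], we do not confine perturbations to a prescribed finite-parameter family. We do not treat the analytic category.

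### Method

The main step is to turn a unipotent point into a spot. The nonlinear terms at a fixed point cannot simply be deleted by a small perturbation. We first create a small invariant circle with neutral normal behaviour (§3). Along such a circle, a slow rotation lets small perturbations accumulate, and their Lie brackets cancel the nonlinear terms one order at a time (§2). Section 4 produces unipotent orbits from cycles, and §5 assembles the proofs.

Section 2 borrows the use of conjugacies commuting with a rational rotation from Anosov and Katok [AK], and the basic loop lemma from Gromov's convex integration. Raising the order of flatness inductively also appears, in dimension one, in [AST].

## 2. Spots near an invariant circle

In §§2–3 we fix an integer $d\ge3$. All maps and vector fields are $C^\infty$, and $\exp X$ is the time-one map of $X$.

Let $K$ be a fixed point or an invariant circle of a local diffeomorphism $F$. We call $F$ *good at $K$* if the following holds for every small neighbourhood $U$ of $K$: there are maps arbitrarily $C^d$-close to $F$, equal to $F$ outside a compact subset of $U$, that have a spot in $U$. A vector field is good if its time-one map is.

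Goodness depends only on the germ along $K$ and is invariant under smooth conjugacy. We use two more rules, for maps and for vector fields.

**(G1)** *Suppose that $F_i\to F$ in $C^d$ on a fixed neighbourhood of $K$, that $F_i$ is good at $K_i$, and that every neighbourhood of $K$ contains $K_i$ for large $i$. Then $F$ is good at $K$.*

Indeed, fix a cutoff $\chi$ supported in $U$ and equal to $1$ near $K$. The maps $F+\chi(F_i-F)$ tend to $F$, and for large $i$ they agree with $F_i$ near $K_i$.

**(G2)** *Goodness depends only on the $d$-jet along $K$.*

Indeed, let $F$ and $\tilde F$ have the same $d$-jet along $K$, and let $\chi_\eta$ be a cutoff at distance $\eta$ from $K$. Then $\|\chi_\eta(\tilde F-F)\|_{C^d}=O(\eta)$, and (G1) applies.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $m\ge2$. On $\mathbb T\times\mathbb R^m$ put $C=\mathbb T\times\{0\}$ and $R_\alpha(\theta,y)=(\theta+\alpha,y)$.

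**Proposition 2.1.** *Let $X=a(y)\partial_\theta+b(y)\partial_y$, where $b(0)=0$ and $Db(0)$ is skew-symmetric. Then $X$ is good at $C$.*

### Weights and averaging

A field $a(\theta,y)\partial_\theta+b(\theta,y)\partial_y$ has *weight $k$* if $a$ and $b$ are homogeneous polynomials in $y$ of degrees $k$ and $k+1$. Weights add under Lie brackets. Let $V_k$ be the finite-dimensional space of $\theta$-independent fields of weight $k$. The symbol $O_k$ denotes, in this section, a field whose Taylor series in $y$ has only terms of weight at least $k$. A prime denotes differentiation in $\theta$, and *mean* refers to the average over $\theta$.

If $W$ has weight $j\ge1$, then $\exp W$ is a germ of diffeomorphism along $C$. On Taylor series,

$$(\exp W)^*X=X+[W,X]+\tfrac12[W,[W,X]]+\cdots,\qquad [W,\partial_\theta]=-W'.\tag{2.1}$$

If $X=\delta\partial_\theta+O_1$ with $\delta\ne0$, this changes $X$ by $-\delta W'+O_{j+1}$. So a conjugacy can add any field of weight $j$ and mean zero, without changing the terms of lower weight. We call this *averaging*. If the added field is $1/q$-periodic in $\theta$, the conjugacy commutes with $R_{1/q}$.

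**Lemma 2.2.** *For $k\ge2$, the space $V_k$ is spanned by brackets $[Y,Z]$, where $Z\in V_{k-1}$ and $Y\in V_1$ has no $\partial_\theta$ component.*

*Proof.* Let $E=\sum y_l\partial_{y_l}$. If $Z\in V_{k-1}$ has no $\partial_{y_i}$ component, then $[y_iE,Z]=(k-1)y_iZ$. This gives every monomial field in $V_k$ except those of the form $y_j^{k+1}\partial_{y_j}$. For these, choose $i\ne j$ and use
$$[y_j^2\partial_{y_i},\,y_iy_j^{k-1}\partial_{y_j}]=y_j^{k+1}\partial_{y_j}-2y_iy_j^k\partial_{y_i}.\qquad\square$$

### Removing one order

**Lemma 2.3.** *Let $1\le k\le d$, $P\in V_k\oplus\dots\oplus V_d$ and $q\ge1$. There are $1/q$-periodic fields $X_\delta$, $\delta>0$, that converge to $P$ in $C^\infty$ on compact sets as $\delta\to0$, with the following property. Near $C$, a diffeomorphism preserving $C$ and commuting with $R_{1/q}$ conjugates $X_\delta$ to*
$$\delta\partial_\theta+P_\delta+O_{d+1},\qquad P_\delta\in V_{k+1}\oplus\dots\oplus V_d.$$

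We will need no bound on the conjugacy or on $P_\delta$.

*Proof.* By averaging, it suffices to reach the form $\delta\partial_\theta+O_{k+1}$. Let $P_k$ be the component of $P$ in $V_k$.

**Case $k\ge2$.** Write $P_k=\sum_\nu[Y_\nu,Z_\nu]$ as in Lemma 2.2. Choose smooth $1/q$-periodic functions $a_\nu(\theta)$ with pairwise disjoint supports and $\int_{\mathbb T}(a_\nu')^2=1$. Put
$$W_1=\sum a_\nu Y_\nu,\qquad W_2=\sum a_\nu'Z_\nu.$$
These have weights $1$ and $k-1$, and $[W_1,W_1']=0$. If $\zeta_\nu(y)$ is the $\partial_\theta$ component of $Z_\nu$, then
$$[W_1,W_2']=\sum\big(a_\nu a_\nu''\,[Y_\nu,Z_\nu]-a_\nu'a_\nu''\,\zeta_\nu Y_\nu\big).$$
Since $\int a_\nu a_\nu''=-1$ and $\int a_\nu'a_\nu''=0$, this field has mean $-P_k$. By (2.1),

$$(\exp sW_1)^*(\exp tW_2)^*(\delta\partial_\theta)=\delta\partial_\theta+U_\delta-\delta st\,[W_1,W_2']+O_{k+1},\tag{2.2}$$

where
$$U_\delta=-\delta s\,W_1'-\delta t\,W_2'-\tfrac12\delta t^2\,[W_2,W_2'].$$

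Take $s=\delta^{-2/3}$ and $t=\delta^{-1/3}$. Then $\delta st=1$, and $U_\delta=O(\delta^{1/3})$ with all derivatives. Set
$$X_\delta=\delta\partial_\theta+U_\delta+P.$$
Modulo $O_{k+1}$, this differs from (2.2) by a field of weight $k$ and mean zero. Remove that difference by averaging, and then undo the two conjugacies in (2.2). The result is $\delta\partial_\theta+O_{k+1}$.

**Case $k=1$.** Write $P_1=\zeta(y)\partial_\theta+Q(y)\partial_y$, with $\zeta$ linear and $Q$ quadratic.

The group $SO(m)$ fixes no nonzero element of $V_1$. Indeed, any two vectors $y,\eta$ are sent to $-y,-\eta$ by some rotation, so invariance would force $\zeta(y)=0$ and $\langle Q(y),\eta\rangle=0$. Hence the Haar average of $g^*P_1$ over $g\in SO(m)$ is zero.

Let $S$ be the linear span of the orbit $\{g^*P_1\}$. A linear functional on $S$ that is nonnegative on the orbit has average zero, so it vanishes. Therefore $0$ is interior, in $S$, to the convex hull of finitely many points $g_i^*P_1$.

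Choose a smooth loop $g_0:\mathbb T\to SO(m)$ through the $g_i$ with $g_0(-\theta)=g_0(\theta)$. As $w$ runs over smooth positive probability densities, the integrals $\int g_0(\theta)^*P_1\,w(\theta)\,d\theta$ fill a convex subset of $S$. Its closure contains each $g_i^*P_1$, so the subset itself contains $0$. Thus some reparametrization $g$ of $g_0$ satisfies $\int g(\theta)^*P_1\,d\theta=0$.

For $h(\theta,y)=(\theta,g(\theta)y)$ we have
$$h^*P_1=g(\theta)^*P_1-\zeta(gy)\,(g^{-1}g'y)\,\partial_y.$$
The last term also has mean zero: its integral is invariant under reparametrization, and for $g_0$ the integrand is odd in $\theta$. Replacing $g(\theta)$ by $g(q\theta)$ keeps both means zero and makes $h$ commute with $R_{1/q}$.

Set $X_\delta=P+\delta\,h_*\partial_\theta$. Since $h$ preserves weights, the weight-one term of $h^*X_\delta=\delta\partial_\theta+h^*P$ has mean zero. Averaging removes it. $\square$

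### Proof of Proposition 2.1

Let $H(k)$ be the statement that $\alpha\partial_\theta+P$ is good at $C$ for all $\alpha\in\mathbb R$ and $P\in V_k\oplus\dots\oplus V_d$. Rational rotations have spots, so (G1) gives $H(d+1)$.

Assume $H(k+1)$. By (G1), it suffices to prove $H(k)$ for rational $\alpha$, say with denominator $q$. With $X_\delta$ from Lemma 2.3,
$$F_\delta:=R_\alpha\circ\exp X_\delta\ \longrightarrow\ R_\alpha\circ\exp P=\exp(\alpha\partial_\theta+P).$$
The conjugacy in that lemma commutes with $R_\alpha$. It therefore takes $F_\delta$ to a map with the same $d$-jet along $C$ as $\exp((\alpha+\delta)\partial_\theta+P_\delta)$. So $F_\delta$ is good by $H(k+1)$ and (G2), and $H(k)$ follows from (G1). By induction, $H(1)$ holds.

In general, write $X=\alpha\partial_\theta+A+P+O_{d+1}$, where $P\in V_1\oplus\dots\oplus V_d$ and the matrix $A=Db(0)$ is identified with its linear field. Let $\mathbf T$ be the torus $\overline{\{e^{tA}\}}$ and $\mathfrak t$ its Lie algebra. The operator $\operatorname{ad}A$ is semisimple on each $V_k$. So the usual normal form procedure, using (2.1) with $W\in V_k$, makes $P$ invariant under $\mathbf T$. By (G2), we drop the remainder.

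Let $\mathcal Z=\{\Theta\in\mathfrak t:e^\Theta=I\}$, a lattice in $\mathfrak t$. For irrational $\alpha$, the set $\mathcal Z+\alpha\mathcal Z$ is dense in $\mathfrak t$. Keeping $\mathbf T$ and $P$ fixed, we may therefore assume by (G1) that $A=\Theta_1+\alpha\Theta_2$ with $\Theta_1,\Theta_2\in\mathcal Z$.

Pulling back by $(\theta,y)\mapsto(\theta,e^{\theta\Theta_2}y)$ gives the field
$$\alpha\partial_\theta+\Theta_1+\tilde P,\qquad \tilde P=P-\zeta(y)\Theta_2,$$
where $\zeta$ is the $\partial_\theta$ component of $P$. The field $\tilde P$ is independent of $\theta$, is $O_1$, and commutes with $\Theta_1$. Since $e^{\Theta_1}=I$, the time-one map is $\exp(\alpha\partial_\theta+\tilde P)$. It is good by $H(1)$ and (G2). $\square$

## 3. Spots near a unipotent point

**Theorem 3.1.** *Let $n\ge3$, and let $F$ be a germ of diffeomorphism of $(\mathbb R^n,0)$ with $DF(0)$ unipotent. Then $F$ is good at $0$.*

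### Creating a neutral circle

Put $l=\lfloor n/2\rfloor-1$. Consider a field $Y$ vanishing at $0$, with eigenvalues $\pm i\beta_0,\dots,\pm i\beta_l$, together with $0$ if $n$ is odd. Suppose that the $\beta_j$ are rationally independent. Its Poincaré–Dulac normal form to order $d$ is

$$\dot z=G,\qquad \dot w=wH,\qquad \dot v_j=v_jH^{(j)}\quad(1\le j\le l).\tag{3.1}$$

Here $z\in\mathbb R$ is present only for odd $n$, and $w,v_j\in\mathbb C$. The functions $G,H,H^{(j)}$ are polynomials in $z$, $s=|w|^2$ and $|v_1|^2,\dots,|v_l|^2$. Subscripts $z$ and $s$ denote partial derivatives.

**Lemma 3.2.** *The field $Y$ is good at $0$ in each of these cases:*

- *$n\ge3$ is odd and $G_s(0)\operatorname{Re}H_z(0)<0$;*
- *$n\ge4$ is even and $\operatorname{Re}H_s(0)=0$.*

*Proof.* By (G2), we may assume that $Y$ equals (3.1). For small $s_0>0$, consider the circle $\{z=0,\ s=s_0,\ v=0\}$. Add real constants of size $O(s_0)$ so that $G$, $\operatorname{Re}H$ and all $\operatorname{Re}H^{(j)}$ vanish on it. The circle is now invariant. In the coordinates $\theta=\arg w/2\pi$ and $y=(z,s-s_0,v)$, the field is independent of $\theta$. Its linearization in each $v_j$ is a rotation field, and $\dot s=2s\operatorname{Re}H$.

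If $n$ is even, add to $H$ a multiple of $s-s_0$, with coefficient $O(s_0)$, so that $\operatorname{Re}H_s=0$ on the circle. The linearization in $s$ is then zero.

If $n$ is odd, the linearization in $(z,s)$ is
$$\begin{pmatrix}G_z&G_s\\2s_0\operatorname{Re}H_z&2s_0\operatorname{Re}H_s\end{pmatrix}.$$
Its trace is $O(s_0)$, because $G_z(0)=0$. Add a multiple of $z$ to $G$ to make the trace zero. The determinant is $-2s_0G_s(0)\operatorname{Re}H_z(0)+O(s_0^2)>0$, so this matrix is conjugate to a skew-symmetric one.

In both cases Proposition 2.1 applies after a linear change of $y$, with $m=n-1\ge2$. Let $s_0\to0$ and use (G1). $\square$

### Proof of Theorem 3.1

**Step 1: reduction to a scalar equation.** We use the classical formal embedding in a flow. Composition with $F$ is a unipotent automorphism of the algebra of $d$-jets of functions at $0$. Its logarithm is a nilpotent derivation. Hence $F$ has the same $d$-jet as $\exp X$ for a field $X$ with $X(0)=0$ and $DX(0)$ nilpotent. By (G2), it suffices to show that $X$ is good.

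By (G1), we may assume that $DX(0)$ is a single Jordan block. For a suitable linear function $u$, the functions $u,Xu,\dots,X^{n-1}u$ are then local coordinates. In them $X$ takes the standard form (compare [BIR])
$$u^{(n)}=\Phi(u,\dot u,\dots,u^{(n-1)}),$$
where $\Phi(0)=0$ and $D\Phi(0)=0$. Write the quadratic part of $\Phi$ as $au^2+2bu\dot u+\cdots$. By (G1) again, we may assume $ab\ne0$.

For a monic real polynomial $p$ of degree $n$, let $X_p$ be the field of the equation $p(d/dt)u=\Phi$. We take
$$p(\mu)=\mu^{\,n-2l-2}(\mu^2+\varepsilon^2)\prod_{j=1}^l(\mu^2+\varepsilon^2\omega_j^2),\qquad 2<\omega_1<\dots<\omega_l.$$
For bounded $\omega$, we have $X_p\to X$ as $\varepsilon\to0$. So it suffices to find, for every small $\varepsilon>0$, a value of $\omega$ in a fixed compact set for which $X_p$ is good.

Let $A$ be the linear part of $X_p$, let $e_n$ be the last coordinate vector, and put $\xi(\mu)=(1,\mu,\dots,\mu^{n-1})$. Then $(\mu-A)\xi(\mu)=p(\mu)e_n$, that is,

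$$(\mu-A)^{-1}e_n=\xi(\mu)/p(\mu).\tag{3.2}$$

Taking residues, the component of $e_n$ along the eigenvector $\xi(\mu)$ of a root $\mu$ is $1/p'(\mu)$.

Put $\lambda=i\varepsilon$, and let $w$ and $z$ be the coordinates along $\xi(\lambda)$ and, for odd $n$, $\xi(0)$. Let $Q(\mu,\nu)$ be the value on $(\xi(\mu),\xi(\nu))$ of the symmetric bilinear form of the quadratic part of $\Phi$. Then

$$Q(\mu,\nu)=a+b(\mu+\nu)+O(|\mu|^2+|\nu|^2).\tag{3.3}$$

**Step 2: odd $n$.** Fix $\omega$ with $1,\omega_1,\dots,\omega_l$ rationally independent. Normalization does not change resonant quadratic terms, so
$$G_s(0)=\frac{2Q(\lambda,\bar\lambda)}{p'(0)},\qquad H_z(0)=\frac{2Q(\lambda,0)}{p'(\lambda)}.$$
Here $p'(0)>0$ and $p'(\lambda)=-2\varepsilon^2\prod_j\varepsilon^2(\omega_j^2-1)<0$. By (3.3), $G_s(0)\operatorname{Re}H_z(0)<0$ for small $\varepsilon$. Lemma 3.2 applies.

**Step 3: even $n$.** Now $l\ge1$. For rationally independent frequencies we compute the first Lyapunov coefficient in the usual way [Ku]. In the original coordinates, the plane $v=0$ of (3.1) is
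$$x=w\xi(\lambda)+\bar w\xi(\bar\lambda)+x_{20}w^2+\bar x_{20}\bar w^2+x_{11}|w|^2+\cdots.$$
Comparing quadratic terms and using (3.2) gives
$$x_{20}=\frac{Q(\lambda,\lambda)}{p(2\lambda)}\,\xi(2\lambda),\qquad x_{11}=\frac{2Q(\lambda,\bar\lambda)}{p(0)}\,\xi(0).$$
Projecting the $w^2\bar w$ terms on $\xi(\lambda)$ then gives $H_s(0)=c(\varepsilon,\omega)$, where

$$p'(\lambda)\,c(\varepsilon,\omega)=\frac{4Q(\lambda,0)Q(\lambda,\bar\lambda)}{p(0)}+\frac{2Q(2\lambda,\bar\lambda)Q(\lambda,\lambda)}{p(2\lambda)}+c_3(\varepsilon).\tag{3.4}$$

The term $c_3(\varepsilon)=O(1)$ comes from the cubic part of $\Phi$. Formula (3.4) defines $c$ continuously for all admissible $\omega$.

Put $\kappa(\omega)=\prod_j(1-4/\omega_j^2)$. Then $p(2\lambda)=-3\kappa\,p(0)$. Also $p(0)$ is positive and of order $\varepsilon^n$, and $p'(\lambda)$ is a positive multiple of $i$. Multiply (3.4) by $p(0)$ and take imaginary parts. By (3.3),
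$$p(0)\,|p'(\lambda)|\operatorname{Re}c=2ab\,\varepsilon\,(2-1/\kappa)+O(\varepsilon^2),$$
uniformly for $\omega$ in compact sets.

Since $l\ge1$, there is a compact path of admissible $\omega$ along which $\kappa$ goes from $1/4$ to $3/4$. For small $\varepsilon$, the function $\operatorname{Re}c$ changes sign along this path, so it vanishes at some $\omega^*$.

Keep $\varepsilon$ fixed and approximate $\omega^*$ by values $\omega$ with $1,\omega_1,\dots,\omega_l$ rationally independent. In the linear eigencoordinates, subtract $\operatorname{Re}c(\varepsilon,\omega)\,w|w|^2$ from $\dot w$. The resulting fields have $\operatorname{Re}H_s(0)=0$, so they are good by Lemma 3.2. They converge to the field $X_p$ for $\omega^*$, which is therefore good by (G1). $\square$

**Corollary 3.3.** *A $C^r$ diffeomorphism with a unipotent periodic orbit in $\Omega$ is a $C^r$ limit of diffeomorphisms with a spot in $\Omega$.*

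*Proof.* If $r<\infty$, first approximate $f$ by a smooth diffeomorphism with the same $1$-jet along the orbit. Let $p$ be the period, and apply Theorem 3.1 to $F=f^p$ at a point of the orbit. A perturbation $G$ of $F$ supported near this point is the return map of $f\circ(F^{-1}G)$, where $F^{-1}G$ is extended by the identity. Since $d$ is arbitrary, this also covers $r=\infty$. $\square$

## 4. Unipotent orbits near a cycle

**Theorem 4.1.** *Let $f$ and $\Gamma$ be as in Theorem B, and assume (a). For every neighbourhood $\Omega$ of $\Gamma$, the map $f$ is a $C^r$ limit of diffeomorphisms with a unipotent periodic orbit in $\Omega$.*

We construct periodic orbits that go once around $\Gamma$, and control all $n$ coefficients of their characteristic polynomials.

### Transition matrices

Choose a point $P_i\in O_i$, of period $p_i$, and a positively oriented chart centred there in which
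$$L_i:=Df^{p_i}(P_i)=K_iD_i.$$
Here $D_i$ is the diagonal matrix of the moduli of the multipliers, in nonincreasing order. The matrix $K_i$ is block diagonal, with entries $\pm1$ and with a rotation of the plane $\langle e_j,e_{j+1}\rangle$ for each pair at $j$. Let $\mathbf T_i$ be the torus of all rotations of these planes. Use the same choices for repeated saddles. Choose also positively oriented charts at the $z_i$.

Let $\Lambda_{i,j}$ be the largest eigenvalue of $\wedge^jD_i$, and let $\Pi_{i,j}$ be the orthogonal projection on its eigenspace. This eigenspace is spanned by $e_1\wedge\dots\wedge e_j$, together with $e_1\wedge\dots\wedge e_{j-1}\wedge e_{j+1}$ if $O_i$ has a pair at $j$. The moduli at a saddle are not all equal, so

$$\Lambda_{i,n}=J_i,\qquad \Lambda_{i,j}>J_i^{j/n}\quad(0<j<n).\tag{4.1}$$

We use the discrete Levinson theorem [BL]: *if $L$ and $A_t$ are invertible real matrices, $L$ is diagonalizable over $\mathbb C$, and $\sum\|A_t-L\|<\infty$, then $A_{N-1}\cdots A_0=(I+o(1))L^N\beta$ for some invertible real matrix $\beta$.*

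Choose $a_i,b_i\ge1$ with $f^{-a_i}z_i\in W^u_{loc}(P_i)$ and $f^{b_i}z_i\in W^s_{loc}(P_{i+1})$. These orbits converge exponentially to the saddles, and $f$ is $C^2$. So there are matrices $\alpha_i,\beta_i$, of positive determinant, such that as $N\to\infty$

$$\begin{aligned}Df^{\,b_i+Np_{i+1}}(z_i)&=(I+o(1))\,L_{i+1}^N\,\beta_i,\\ Df^{-a_i-Np_i}(z_i)&=(I+o(1))\,L_i^{-N}\alpha_i^{-1}.\end{aligned}\tag{4.2}$$

Put $T_i=\beta_i\alpha_i$. Let $\Delta_j$ denote the upper-left $j\times j$ minor. Let $\mathcal J$ be the set of $j\in\{1,\dots,n-1\}$ at which no saddle of $\Gamma$ has a pair.

**Lemma 4.2.** *For each $j\in\mathcal J$ there is an index $i(j)$ with $\Delta_j(T_{i(j)})=0$.*

*Proof.* Put $F^0=\langle e_1,\dots,e_j\rangle$ and $E^0=\langle e_{j+1},\dots,e_n\rangle$. If all $\Delta_j(T_i)$ are nonzero, then $\alpha_iF^0$ and $\beta_i^{-1}E^0$ are complementary subspaces at $z_i$. Every saddle has $|\lambda_j|>|\lambda_{j+1}|$. So by (4.2) the iterates of these subspaces converge, in both time directions, to the corresponding spectral subspaces at the saddles.

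We obtain a continuous invariant splitting over $\Gamma$. It is dominated near the saddles, and each orbit spends a bounded time elsewhere. Hence it is dominated on $\Gamma$, contrary to (a). $\square$

### Linear algebra

**Lemma 4.3.** *Let $T\in GL_n(\mathbb R)$ and $\mathcal I\subset\{1,\dots,n-1\}$, with $\Delta_j(T)=0$ for $j\in\mathcal I$. Arbitrarily near $T$ there is a matrix at which $\Delta_j$ vanishes exactly for $j\in\mathcal I$, and at which the differentials $d\Delta_j$, $j\in\mathcal I$, are independent.*

*Proof.* Let $B_-$ and $B_+$ be the groups of invertible lower and upper triangular matrices. Left multiplication by an element of $B_-$, or right multiplication by an element of $B_+$, multiplies each $\Delta_j$ by a nonzero constant. By the Bruhat decomposition, we may assume that $T$ is a permutation matrix $w$.

For $j\in\mathcal I$, the permutation $w$ does not preserve $\{1,\dots,j\}$. So the transposition $s_j=(j\ \ j{+}1)$ occurs in any reduced word for $w$. In one such word, keep one occurrence of each $s_j$, $j\in\mathcal I$, and delete all other letters. The product $c$ satisfies $c\le w$ in the Bruhat order [BjB, §2.2].

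It follows that $w\in\overline{B_-cB_+}$. To check this over $\mathbb R$, recall that the order is generated by steps $w'<w''$ that change a $2\times2$ submatrix from $\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Inserting $\left(\begin{smallmatrix}t&1\\1&0\end{smallmatrix}\right)$ instead, with $t\ne0$, gives an element of $B_-w'B_+$ that tends to $w''$ as $t\to0$.

It remains to verify the conclusion at $c$. In each factor $s_j$ of $c$, replace the $(j,j)$ entry by $t_j$. Every factor $s_k$ with $k\ne j$, so modified, is block diagonal for $\mathbb R^j\oplus\mathbb R^{n-j}$, with blocks of determinant $\pm1$. So the minor $\Delta_j$ of the product is $\pm t_j$ for $j\in\mathcal I$, and $\pm1$ otherwise. $\square$

For $S=(S_1,\dots,S_\ell)\in GL_n(\mathbb R)^\ell$ and $1\le j\le n$, define
$$\tau_j(S)=\operatorname{tr}\big((\wedge^jS_\ell)\,\Pi_{\ell,j}\cdots(\wedge^jS_1)\,\Pi_{1,j}\big).$$

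**Lemma 4.4.** *There are $T_i'$ arbitrarily near $T_i$, and $R_i\in\mathbf T_i$, such that at $S^*=(T_i'R_i)_i$ the map $(\tau_1,\dots,\tau_n)$ is a submersion, with $\tau_1=\dots=\tau_{n-1}=0$ and $\tau_n>0$.*

*Proof.* Apply Lemma 4.3 to each $T_i$ with $\mathcal I=\{j\in\mathcal J:i(j)=i\}$, and call the result $T_i'$. For $j\in\mathcal J$ we have $\tau_j(S)=\prod_i\Delta_j(S_i)$, and exactly one factor vanishes at $T'$. So these $\tau_j$ vanish at $T'$ and have independent differentials. This remains true after multiplying each $T_i'$ on the right by an invertible diagonal matrix or an element of $\mathbf T_i$.

Now let $j<n$ with $j\notin\mathcal J$. The value $\tau_j((T_i'Z_i)_i)$ is a polynomial in the entries of diagonal matrices $Z_i$. When each $Z_i$ is the projection on the first $j$ coordinates, it equals $\prod_i\Delta_j(T_i')\ne0$. So after multiplying by generic diagonal matrices near $I$, we may assume $\tau_j(T')\ne0$ for all such $j$.

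For each such $j$, choose $i(j)$ so that $O_{i(j)}$ has a pair at $j$. Multiply the $i(j)$-th matrix on the right by the rotation through an angle $\vartheta_j$ in $\langle e_j,e_{j+1}\rangle$. This rotation acts trivially on the range of $\Pi_{i(j),k}$ for $k\ne j$, and as a rotation through $\vartheta_j$ for $k=j$. So it changes only $\tau_j$, which becomes $A_j\cos\vartheta_j+B_j\sin\vartheta_j$ with $A_j\ne0$. Choose $\vartheta_j$ to be a zero of this function; the zero is simple. This defines the $R_i$.

Finally, $\tau_n(S^*)=\prod\det T_i'>0$. Consider a linear relation among the $d\tau_j$ at $S^*$. Scaling $S_1$ changes only $\tau_n$, since the other $\tau_j$ are homogeneous and vanish. So $d\tau_n$ does not occur in the relation. Varying $\vartheta_j$ excludes $d\tau_j$ for the other $j\notin\mathcal J$. The remaining differentials are independent. $\square$

### Passage near a saddle

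**Lemma 4.5.** *Let $g_\nu\to f$ in $C^2$. Suppose that $O_i$ is a periodic orbit of $g_\nu$, with*
$$Dg_\nu^{p_i}(P_i)=e^{\sigma_\nu}K_{i,\nu}D_i,\qquad K_{i,\nu}\in K_i\mathbf T_i.$$
*Let $k=k(\nu)\to\infty$ with $K_{i,\nu}^{\,k}\to R_i$. Then, for large $\nu$, there are orbit segments of $g_\nu$ with the following properties. Their initial points tend to $z_{i-1}$, their final points tend to $z_i$, and their other points approach $\Gamma\setminus\{z_1,\dots,z_\ell\}$ uniformly. Their derivatives $M_{i,\nu}$ satisfy*
$$(e^{j\sigma_\nu}\Lambda_{i,j})^{-k}\wedge^jM_{i,\nu}\ \longrightarrow\ \wedge^j(\alpha_iR_i)\;\Pi_{i,j}\,\wedge^j\beta_{i-1}\qquad(1\le j\le n).$$

*Proof.* Put $G=g_\nu^{p_i}$. Take points on the local stable and unstable manifolds of $P_i$ for $G$ that converge to $f^{b_{i-1}}z_{i-1}$ and $f^{-a_i}z_i$. Form a pseudo-orbit of length $k$ between them: follow the forward orbit of the first for $\lfloor k/2\rfloor$ steps, then jump to the backward orbit of the second.

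The jump is exponentially small in $k$. Lipschitz shadowing near a hyperbolic fixed point gives a true orbit $\xi_0,\dots,\xi_k$ at an exponentially small distance. Hence
$$|\xi_t|\le C(\rho^t+\rho^{k-t}),$$
with $C$ and $\rho<1$ independent of $\nu$. Extend this orbit by $b_{i-1}$ iterates of $g_\nu$ backwards and $a_i$ forwards. This is the required segment.

The matrix $\hat L_\nu=\wedge^j(K_{i,\nu}D_i)/\Lambda_{i,j}$ has norm $1$, and
$$(e^{j\sigma_\nu}\Lambda_{i,j})^{-1}\wedge^jDG(\xi_t)=\hat L_\nu+O(\rho^t+\rho^{k-t}).$$
So all partial products of these factors are uniformly bounded. Replacing the factors with $N\le t<k-N$ by $\hat L_\nu$ changes the total product by $O(\rho^N)$, uniformly in $\nu$.

Fix $N$ and let $\nu\to\infty$. The middle block $\hat L_\nu^{\,k-2N}$ tends to $\wedge^j(K_i^{-2N}R_i)\,\Pi_{i,j}$. The two ends tend to the corresponding products for $f$. By (4.2), the modified product tends to
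$$\wedge^j\alpha_i\;\hat L^N(I+o(1))\;\wedge^j(K_i^{-2N}R_i)\,\Pi_{i,j}\;(I+o(1))\hat L^N\,\wedge^j\beta_{i-1},$$
where $\hat L=\wedge^jL_i/\Lambda_{i,j}$ and $o(1)$ refers to $N\to\infty$.

The matrices $\hat L$, $\wedge^jK_i$, $\wedge^jR_i$ and $\Pi_{i,j}$ commute and have norm $1$, and $\hat L\,\Pi_{i,j}=(\wedge^jK_i)\Pi_{i,j}$. Letting $N\to\infty$ gives the claim. $\square$

### Proof of Theorem 4.1

Fix disjoint closed balls $B_i$ centred at $z_i$ with $B_i\cap\Gamma=\{z_i\}$. Suppose that points $y_i,x_{i+1}$ are near $z_i$ and that matrices $E_i$ are near $I$. Cutting off affine maps gives a diffeomorphism $h$, supported in $\bigcup B_i$ and $C^\infty$-close to the identity, with
$$h(y_i)=x_{i+1},\qquad Dh(y_i)=E_i.$$
Fix $T_i'$, $R_i$ and $S^*$ from Lemma 4.4, with $E_i^*=\beta_i^{-1}T_i'\alpha_i^{-1}$ as near $I$ as we wish.

**Choice of passage times.** By (a), there are weights $w_i\ge0$ with $\sum w_i=1$ and $\sum w_i\log J_i=0$.

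For each $\nu$ and each distinct saddle, choose $K_{i,\nu}\in K_i\mathbf T_i$ within $1/\nu$ of $K_i$, so that $K_{i,\nu}^2$ generates a dense subgroup of $\mathbf T_i$. A minimal rotation visits each open set with bounded gaps. So we can choose integers $k_i\ge\nu$, with sum $k$, such that
$$\|K_{i,\nu}^{k_i}-R_i\|<1/\nu,\qquad |k_i/k-w_i|<1/\nu.$$
Put
$$N_j=\prod_i(e^{j\sigma_\nu}\Lambda_{i,j})^{k_i},$$
where $\sigma_\nu$ is determined by the condition $N_n=1/\tau_n(S^*)$. The choice of weights gives $\sigma_\nu\to0$. By (4.1), $N_j\to\infty$ for $0<j<n$.

A perturbation supported near the points $P_i$ gives diffeomorphisms $g_\nu\to f$ in $C^r$ with the same saddle orbits and with $Dg_\nu^{p_i}(P_i)=e^{\sigma_\nu}K_{i,\nu}D_i$.

**Closing the orbit.** Lemma 4.5 gives, for each $i$, a segment from a point $x_i$ near $z_{i-1}$ to a point $y_i$ near $z_i$. For large $\nu$ the segments lie in $\Omega$, and their intermediate points avoid all the balls. With $h$ as above, they join into a periodic orbit of $h\circ g_\nu$ that visits each ball once. The derivative over its minimal period is
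$$\mathcal M_\nu(E)=E_\ell M_{\ell,\nu}\cdots E_1M_{1,\nu}.$$
By Lemma 4.5 and cyclicity of the trace,
$$N_j^{-1}\operatorname{tr}\wedge^j\mathcal M_\nu(E)\ \longrightarrow\ \tau_j\big((\beta_iE_i\alpha_iR_i)_i\big).$$
These are polynomials in $E$ of bounded degree, so the convergence is $C^1$ on compact sets. By Lemma 4.4, the limit map is a submersion at $E^*$, with value $(0,\dots,0,\tau_n(S^*))$.

The vectors $\big(\binom nj/N_j\big)_{j=1}^n$ converge to this same value. By the inverse function theorem, for large $\nu$ there are $E^\nu\to E^*$ with
$$\operatorname{tr}\wedge^j\mathcal M_\nu(E^\nu)=\binom nj\qquad(1\le j\le n).$$
The characteristic polynomial of $\mathcal M_\nu(E^\nu)$ is then $(t-1)^n$. $\square$

## 5. Proofs of the main results

We use two known theorems.

**Realization near the identity** ([BGH, Theorem A], strengthening [Tu, Theorem 1]). *Let $G$ be a smooth diffeomorphism of a closed $n$-ball $B$, isotopic to the identity with support in the interior. Let $D$ be an open $n$-ball. Arbitrarily $C^\infty$-close to the identity there is a compactly supported diffeomorphism $g$ of $D$ with the following property. For some smooth embedding $\psi:B\to D$ and some $N$, the sets $g^i\psi(B)$, $0\le i<N$, are pairwise disjoint, and $g^N\circ\psi=\psi\circ G$.*

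In [BGH], $g$ is a diffeomorphism of a closed ball. Extending it to a larger ball gives this form.

**Newhouse's theorem in higher dimension** ([GTS, PV, Ro]; see [MT, §1.1]). *If a $C^r$ diffeomorphism, $r\ge2$, has a saddle with a homoclinic tangency, then arbitrarily near it there is a nonempty open set in which homoclinic tangencies of the continuation of this saddle are dense.*

**Lemma 5.1.** *In a set $\mathcal N$ as in Corollary C, a dense set of maps have a cycle of generic saddles satisfying (a).*

*Proof.* Near any map of $\mathcal N$, the finitely many listed saddles persist, together with their homoclinic relations, their pairs and the inequalities for their Jacobians. They and $P$ are generic on an open dense subset. In that subset, take a map with a homoclinic tangency of $P$.

Form a cycle that follows the tangent orbit and then visits the other listed saddles along transverse connections. The pairs exclude a dominated splitting with $\dim F\ne u$. A dominated splitting with $\dim F=u$ would equal $TW^s(P)\oplus TW^u(P)$ along the tangent orbit, which is impossible. $\square$

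**Lemma 5.2.** *There is a nonempty open set $\mathcal V_0\subset\mathcal E^r$ in which maps with a unipotent periodic orbit in $\operatorname{int}\mathbb B$ are dense.*

*Proof.* Build a horseshoe with one unstable direction by mapping finitely many thin horizontal slabs of a cylinder affinely onto disjoint thin vertical columns. The linear parts $\operatorname{diag}(\gamma,A)$ can be prescribed freely, provided that $\gamma$ is large, $A$ is small and $\det A>0$. So the fixed points can be made to include one with Jacobian less than $1$, one with Jacobian greater than $1$, and one with a pair at each $j=2,\dots,n-1$.

Let $P$ be one of these fixed points. Take a small ball centred on $W^u_{loc}(P)$, away from the slabs. Map it, preserving orientation, to a small ball centred on $W^s_{loc}(P)$, away from the columns, so as to create a tangency.

By the disc theorem, these maps of disjoint balls extend to a compactly supported diffeomorphism of $\mathbb R^n$. Rescale it and compose it with a radial contraction supported near $\partial\mathbb B$. We obtain an orientation-preserving diffeomorphism of $S^n$ that maps $\mathbb B$ into its interior and has the horseshoe in $\mathbb B$.

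Newhouse's theorem gives a nearby open set $\mathcal N$ as in Corollary C. The cycles of Lemma 5.1 lie in $\operatorname{int}\mathbb B$, because the unstable manifolds do. By Theorem 4.1, maps with a unipotent orbit in $\operatorname{int}\mathbb B$ are dense in $\mathcal N$. Restriction to $\mathbb B$ is continuous and open, so we may take $\mathcal V_0=\{f|_{\mathbb B}:f\in\mathcal N\}$. $\square$

**Proof of Theorem A.** Let $\mathrm{Spot}$ and $\mathrm{Uni}$ be the sets in items 2 and 3. Clearly $\mathrm{Spot}\subset\mathrm{Uni}$, and by Corollary 3.3 the two sets have the same closure.

For a nonempty open set $\mathcal V\subset\mathcal E^r$, let $\mathcal O(\mathcal V)$ be the set of diffeomorphisms having a renormalization in $\Omega$ that belongs to $\mathcal V$. This set is open. We claim that

$$\mathcal O(\mathcal V_0)\ \subset\ \overline{\mathrm{Uni}}\ =\ \overline{\mathrm{Spot}}\ \subset\ \overline{\mathcal O(\mathcal V)}.\tag{5.1}$$

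For the first inclusion, let $F=\psi^{-1}f^N\psi|_{\mathbb B}\in\mathcal V_0$ be a renormalization. Choose $F'$ near $F$ with a unipotent orbit in $\operatorname{int}\mathbb B$. Extend $f^{-N}\psi F'\psi^{-1}$ from $\psi(\mathbb B)$ to a diffeomorphism $h$ near the identity, supported in a fixed small neighbourhood of $\psi(\mathbb B)$. Because the first $N$ images of $\psi(\mathbb B)$ are disjoint, $f\circ h$ has the renormalization $F'$. Hence $f\circ h\in\mathrm{Uni}$.

For the last inclusion, let $f$ have a spot $D$ in $\Omega$. Choose a smooth $F\in\mathcal V$. By the disc theorem, $F$ extends to a diffeomorphism $G$ of a large ball, isotopic to the identity with support in the interior. The realization theorem gives $g$ supported in $D$ and arbitrarily near the identity. The first return map of $f\circ g$ to $D$ is $g$. So $F$ is a renormalization of $f\circ g$ in $\Omega$. This proves (5.1).

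Put $\mathcal U(\Omega)=\mathcal O(\mathcal V_0)$. Taking $\mathcal V=\mathcal V_0$ in (5.1) shows that the three closures agree. They are nonempty, since the identity has a spot.

Let $(\mathcal V_i)$ be a countable base of nonempty open sets of $\mathcal E^r$. The set of maps universal in $\Omega$ is $\bigcap_i\mathcal O(\mathcal V_i)$, and it is contained in $\mathcal U(\Omega)$. By (5.1), each $\mathcal O(\mathcal V_i)\cap\mathcal U(\Omega)$ is open and dense in $\mathcal U(\Omega)$. So the intersection is residual in $\mathcal U(\Omega)$. $\square$

**Proof of Theorem B.** Theorems 4.1 and A show that (a) implies (b).

Suppose that (a) fails. If $\Gamma$ has a dominated splitting, then so does every compact invariant set near $\Gamma$ of every map $C^1$-near $f$. If all $J_i<1$, then $|\det Df^N|<1/2$ on $\Gamma$ for some $N$, and this inequality persists near $\Gamma$ for nearby maps. The case where all $J_i>1$ is symmetric.

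In each case there is a neighbourhood $\Omega$ of $\Gamma$ in which no map near $f$ has a unipotent orbit. By Theorem A, (b) fails. $\square$

**Proof of Corollary C.** By Lemma 5.1 and Theorem B, $\mathcal N\subset\overline{\mathcal U(M)}$. So $\mathcal U(M)\cap\mathcal N$ is open and dense in $\mathcal N$, and Theorem A applies. $\square$

**Proof of Corollary D.** The two saddles in [Ov] each have distinct positive multipliers, so they are generic, and $J_1<1<J_2$.

A dominated splitting with $\dim F=1$ would equal $TW^s\oplus TW^u$ along both connections. The heteroclinic tangency excludes this.

For a dominated splitting with $\dim F=2$, the bundle $F$ along each connection would be tangent to the extended unstable manifold, and $E$ would be tangent to the strong stable leaf. The definition of a non-simple connection in [Ov] is exactly that these two are not transverse, and each of Cases I–III has such a connection.

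Hence (a) holds, and Theorems B and A apply. $\square$
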